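\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Systems of quadratic forms over finite fields]{Systems of quadratic forms over finite fields\\with applications to $p$-adic zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $K$ be a finite extension of $\Q_p$ and let $\beta(r,K)$ be the largest number of variables in which $r$ quadratic forms over $K$ can fail to have a nontrivial common zero. Artin's conjecture predicts that $\beta(r,K)=4r$, whereas the earlier upper bounds that hold for every $K$ are quadratic in $r$. We prove that $\beta(r,K)<16r$ for odd $p$ and $\beta(r,K)<18r$ for $p=2$. We regard the reduction of a system as an additive code of symmetric bilinear forms and bound its inner distribution. We then combine these bounds with a modular counterpart of the quadratic Gauss sum to produce a nonsingular zero. As an application, a smooth complete intersection of $r$ rational quadrics in at least $18r$ variables has a rational point whenever it has a real point.
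\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$ and let $\beta(r,K)$ be the largest $n$ for which there are $r$ quadratic forms in $n$ variables over $K$ without a nontrivial common zero. Taking $r$ anisotropic quaternary forms in disjoint sets of variables shows that $\beta(r,K)\ge 4r$. Artin's conjecture for systems of quadratic forms asserts that equality holds. In this paper we determine the order of growth of $\beta(r,K)$.

The conjecture is classical for $r=1$ and was proved for $r=2$ in~\cite{Dem1956} and~\cite{BirLewMur1962}. For larger $r$, it holds when $p$ is large in terms of $r$ and $[K:\Q_p]$, by the theorem of Ax and Kochen~\cite{AxKoc1965}. Heath-Brown~\cite{Hea2010} proved it whenever the residue field has at least $(2r)^r$ elements. Much less is known for a fixed field. W.~M.~Schmidt~\cite{Sch1980} obtained a bound that is quadratic in $r$, and Leep~\cite{Lee1984} reduced it to $2r^2+O(r)$. The later refinements~\cite{Mar1997},~\cite{Die2004},~\cite{Hea2010a} affect only the terms of lower order. To our knowledge, no subquadratic bound was known for any $K$. We prove that
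\begin{equation}
\beta(r,K)<\begin{cases}
16r & \text{for odd $p$}\\
18r & \text{for $p=2$}.
\end{cases}   \label{eqn:main}
\end{equation}
Hence $\beta(r,K)$ grows linearly, uniformly in $K$. We do not reach the conjectured constant $4$.

Our count of zeros resembles the approach of K.-U.~Schmidt~\cite{Sch2015} to codes derived from quadratic forms, whose language of inner distributions we adopt. There a linear space of forms is treated as an additive subset of the association scheme of symmetric bilinear forms. Each form contributes to a count of zeros an amount that depends only on its rank and type, and so such counts are governed by the inner distribution. We recall this in Section~\ref{sec:systems}. The systems arising from $p$-adic fields may contain many forms of small rank, and then the contributions are too large to be treated as error terms. We therefore also attach to each form a complex in characteristic $p$, whose cohomology takes over the role of the Gauss sum.

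In Section~\ref{sec:sparse} we study sparse systems, in which few forms vanish on any given subspace. We bound their inner distributions, first over a fixed finite field and then over its extensions. The first bound already leads to $\beta(r,K)=O(r\log r)$. The second gives a nonvanishing theorem, from which we obtain nonsingular zeros in Section~\ref{sec:zeros}. In Section~\ref{sec:padic} we deduce~\eqref{eqn:main} and give an application to rational points.

Several ingredients come from elsewhere. The reduction to a sparse system is the minimisation method of~\cite{BirLewMur1962},~\cite{Sch1980}, and~\cite{Hea2010}. The closest earlier work is~\cite{Hea2010}, where zeros of minimised systems are counted by character sums, and forms of small rank are controlled through tangent spaces. Our complexes are modelled on the Bernstein--Gelfand--Gelfand correspondence and on support varieties~\cite{Car1983},~\cite{AvrBuc2000}. A related nonvanishing theorem for products of linear forms in characteristic three was proved by Yu~\cite{Yu2025} with a different method. Further sources are named where they are used.

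\section{Systems of quadratic forms}
\label{sec:systems}

Let $V$ be a vector space of dimension $n$ over a field. A \emph{system} on $V$ is a vector space $Y$ of quadratic forms on $V$, of dimension $r\ge 1$. Each $Q\in Y$ has a symmetric bilinear form
\[
B_Q(x,y)=Q(x+y)-Q(x)-Q(y).
\]
In every characteristic, the \emph{rank} and the \emph{radical} of $Q$ are understood to be those of $B_Q$. A \emph{zero} of $Y$ is a vector $x$ with $Q(x)=0$ for all $Q\in Y$. It is \emph{nonsingular} if $x\notin\rad Q$ for all nonzero $Q\in Y$. For subspaces $W$ and $W'$ of $V$, write
\[
Y(W,W')=\{Q\in Y:B_Q(W,W')=0\}\quad\text{and}\quad Y(W)=Y(W,W).
\]
Given $\alpha>0$, we call $Y$ \emph{$\alpha$-sparse} if
\[
\dim Y(W)\le\alpha\codim W\quad\text{for every subspace $W$ of $V$}.
\]
Taking $W=\rad Q$, we see that each nonzero $Q$ in such a system has rank at least $1/\alpha$.

Suppose that the field is $\F_q$. Let $a_i(W)$ be the number of $Q\in Y$ for which $Q|_W$ has rank $i$. We call $(a_i(W))$ the \emph{inner distribution} of $Y$ on $W$ and put
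\[
E_W(s)=\sum_i a_i(W)\,q^{-si}.
\]
Let $N(W)$ be the number of zeros of $Y$ in $W$. For odd $q$, one can split $a_i(W)$ according to type into $a_{i,1}(W)+a_{i,-1}(W)$. The eigenvalues of the association scheme then give
\[
q^{r-\dim W}N(W)=\sum_s\eta(-1)^sq^{-s}\big(a_{2s,1}(W)-a_{2s,-1}(W)\big),
\]
where $\eta$ is the quadratic character (see~\cite[Lemma~3.2]{Sch2015}). We need only the following weaker estimate, which holds for all $q$.

\begin{lemma}
\label{lem:count}
We have $N(W)\le q^{\dim W-r}E_W(1/2)$ and
\[
N(V)\ge q^{n-r}\big(2-E_V(1/2)\big).
\]
\end{lemma}
\begin{proof}
Let $\chi$ be a nontrivial additive character of $\F_q$ and put $S_Q=\sum_{x\in W}\chi(Q(x))$. Then $q^rN(W)=\sum_{Q\in Y}S_Q$ and $S_0=q^{\dim W}$. If $Q|_W$ has rank $i$, then
\[
\abs{S_Q}^2=\sum_{y\in W}\chi(Q(y))\sum_{x\in W}\chi(B_Q(x,y))\le q^{2\dim W-i}.
\]
Both inequalities follow.
\end{proof}

Next we describe the modular counterpart of the sums $S_Q$. Let $\Fb$ be an algebraic closure of $\F_p$ and let $Y$ be a system over $\Fb$ with basis $Q_1,\dots,Q_r$. Put
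\[
A=\Fb[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p).
\]
This algebra does not depend on the choice of coordinates on $V$, and $Q^p=0$ in $A$ for each $Q\in Y$. Let
\[
C=A\otimes\Lambda(e_1,\dots,e_r)
\]
be the Koszul complex, whose differential $\partial$ is the $A$-linear antiderivation with $\partial e_\ell=Q_\ell$. We grade $C$ by giving each $x_k$ the \emph{weight} $1$ and each $e_\ell$ the weight $2-p$. The elements
\[
z_\ell=Q_\ell^{p-1}e_\ell
\]
have weight $p$ and satisfy $\partial z_\ell=0$. Hence, for each $\zeta\in\Fb^r$, the operator
\begin{equation}
D_\zeta\,y=\partial y+(\zeta_1z_1+\cdots+\zeta_rz_r)\,y   \label{eqn:D}
\end{equation}
raises the weight by $p$ and satisfies $D_\zeta^2=0$. Just as large rank makes $S_Q$ small, it forces the cohomology of $D_\zeta$ into large weights.

\begin{theorem}
\label{thm:local}
Let $t\in\Fb^r$ be nonzero and put $\zeta=(t_1^p,\dots,t_r^p)$. Suppose that $Q=\sum_\ell t_\ell Q_\ell$ has rank $i$ and radical $W$. Let $g$ be the codimension in $W$ of the set of zeros of $Y$ in $W$. Then the cohomology of $(C,D_\zeta)$ vanishes in all weights less than
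\[
\tfrac12(p-1)\,i-(p-2)(r-g).
\]
\end{theorem}

The proof is given in the appendix.

\section{Properties of sparse systems}
\label{sec:sparse}

\subsection{Bounds on inner distributions}

In this subsection we work over a fixed finite field. The main result is the following.

\begin{theorem}
\label{thm:inner}
Let $Y$ be an $\alpha$-sparse system over $\F_q$. For every subspace $W$ and every integer $k\ge 0$, we have
\[
\log_q E_W(k\alpha)\le\alpha\codim W+2r/2^k.
\]
\end{theorem}

We shall compare a pair of forms with its sum, in the spirit of the fibring arguments of~\cite{GowGreManTao2025}. This requires an inequality between ranks.

\begin{lemma}
\label{lem:rank}
Let $B$ and $B'$ be symmetric bilinear forms on $W$ and let $U$ be the radical of $B+B'$. Then
\[
\rank B+\rank B'\ge\rank(B+B')+2\rank B|_U.
\]
\end{lemma}
\begin{proof}
Choose a subspace $U_0$ of $U$ of dimension $\rank B|_U$ on which $B$ is nondegenerate. Let $U_1$ be its orthogonal complement in $W$ with respect to $B$. Since $B'=-B$ on $U_0\times W$, the decomposition $W=U_0\oplus U_1$ is also orthogonal for $B'$. On $U_0$, both forms are nondegenerate and their sum vanishes. It remains to use the subadditivity of the rank on $U_1$.
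\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inner}]
Put
\[
u_k=\max_W\big(\log_qE_W(k\alpha)-\alpha\codim W\big).
\]
Then $u_0\le r$. As $s\to\infty$, we have $E_W(s)\to\abs{Y(W)}$, and so $u_k\to 0$ by sparsity. Fix $W$ of codimension $w$ and let $W_Q$ be the radical of $Q|_W$, which has codimension $w+\rank Q|_W$ in $V$. Expand $E_W(k\alpha)^2$ as a sum over pairs of forms and group the pairs according to their sum $Q$. For $k\ge1$, Lemma~\ref{lem:rank} gives
\[
E_W(k\alpha)^2\le\sum_{Q\in Y}q^{-k\alpha\rank Q|_W}E_{W_Q}(2k\alpha)\le q^{u_{2k}+\alpha w}\,E_W\big((k-1)\alpha\big).
\]
Hence $2u_k\le u_{k-1}+u_{2k}$. The numbers $v_k=2r(2^{-k}-2^{-2k-1})$ tend to zero and satisfy $v_0=r$ and $2v_k\ge v_{k-1}+v_{2k}$. If $u_k-v_k$ had a positive maximum, then the least $k$ attaining it would be positive and would violate these inequalities. Therefore $u_k\le v_k\le 2r/2^k$.
\end{proof}

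\begin{corollary}
\label{cor:log}
Let $k\ge 2$ be an integer with $2^k\ge 2r$ and put $\alpha=1/(2k+2)$. Then every $\alpha$-sparse system of dimension $r$ over $\F_q$ has at least $q^{n-r-1}/2$ nonsingular zeros.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:inner}, we have $E_W(1/2)\le E_W(k\alpha)\le q^{1+\alpha\codim W}$. Since nonzero forms have rank at least $1/\alpha$, we also have
\[
E_V\big((k+j)\alpha\big)-1\le q^{-j}(q-1)\quad\text{for $j\ge 0$}.
\]
Taking $j=1$ and using Lemma~\ref{lem:count}, we get $N(V)\ge q^{n-r-1}$. Taking $j=k+1$, we find that the number of singular zeros is at most
\[
\frac{1}{q-1}\sum_{Q\ne0}N(\rad Q)\le\frac{q^{n-r+1}}{q-1}\big(E_V(1-\alpha)-1\big)\le q^{n-r-k}.\qedhere
\]
\end{proof}

Such a lower bound is impossible for constant $\alpha$. Indeed, $r$ nondegenerate forms in disjoint sets of $m$ variables span a $(2/m)$-sparse system. For fixed $m$ and $q$, the proportion of its zeros that are nonsingular is exponentially small in $r$.

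\subsection{Extension of the ground field}

Sparsity is not preserved under field extensions, but at most a factor $2$ is lost. We need this in the following more precise form. The proof adapts Kempf's uniqueness argument~\cite{Kem1978}, in the setting of Derksen's $G$-stable rank~\cite{Der2022}.

\begin{proposition}
\label{pro:descent}
Let $Y$ be an $\alpha$-sparse system on $V$ over $\F_p$, and let $\overline Y$ and $\overline V$ be obtained by extending scalars to $\Fb$. For all subspaces $W_1\subseteq W_2$ of $\overline V$, we have
\[
\dim\overline Y(W_1)+\dim\overline Y(W_1,W_2)\le2\alpha\,(\codim W_1+\codim W_2).
\]
\end{proposition}
\begin{proof}
By a \emph{gauge} on a vector space we mean a nonnegative real function $a$ such that $\{x:a(x)\le s\}$ is a subspace for each $s\ge0$. A basis $(v_k)$ is \emph{adapted} to $a$ if $a(\sum\lambda_kv_k)=\max\{a(v_k):\lambda_k\ne0\}$. Any two gauges have a common adapted basis, because any two flags do. Write $\abs{a}$ for the sum and $\|a\|^2$ for the sum of the squares of the values of $a$ on an adapted basis.

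Call a pair of gauges $a$ on $\overline V$ and $c$ on $\overline Y$ \emph{admissible} if
\[
B_Q(x,y)\ne0\quad\Longrightarrow\quad a(x)+a(y)+c(Q)\ge1.
\]
It is enough to check this on adapted bases. We claim that every admissible pair satisfies
\begin{equation}
2\alpha\abs{a}+\abs{c}\ge r.   \label{eqn:cost}
\end{equation}

First suppose that $a$ and $c$ are invariant under the Frobenius map. For $0\le s<1/2$, the subspaces $W_s=\{x:a(x)\le s\}$ and $Y_s=\{Q:c(Q)<1-2s\}$ are then defined over $\F_p$, and $Y_s\subseteq\overline Y(W_s)$. Hence $r-\codim Y_s\le\alpha\codim W_s$. Integration over $s$ gives $r/2-\abs{c}/2\le\alpha\abs{a}$, which is~\eqref{eqn:cost}.

Now suppose that some admissible pair violates~\eqref{eqn:cost}. Then, for some $\epsilon>0$, the function
\[
\Phi(a,c)=2\alpha\abs{a}+\abs{c}+\epsilon\,(\|a\|^2+\|c\|^2)
\]
takes a value less than $r$ on an admissible pair. For fixed adapted bases, the values of the admissible pairs on these bases form a closed convex set. This set depends only on which of the numbers $B_Q(x,y)$ vanish on the bases, and so there are only finitely many such sets. Therefore $\Phi$ attains its minimum. The minimiser is unique, since two minimisers have common adapted bases and $\Phi$ is strictly convex in these bases. It is thus invariant under the Frobenius map, which contradicts the first case. This proves~\eqref{eqn:cost}.

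Let $a$ be $0$ on $W_1$, be $1/2$ on the rest of $W_2$, and be $1$ elsewhere. Let $c$ be $0$ on $\overline Y(W_1,W_2)$, be $1/2$ on the rest of $\overline Y(W_1)$, and be $1$ elsewhere. This pair is admissible, and
\[
2\abs{a}=\codim W_1+\codim W_2,\qquad 2\abs{c}=2r-\dim\overline Y(W_1)-\dim\overline Y(W_1,W_2).
\]
Substitution into~\eqref{eqn:cost} completes the proof.
\end{proof}

For systems that are sparse over $\Fb$, the inner distributions over large finite fields have the following geometric consequences.

\begin{lemma}
\label{lem:dimensions}
Let $Y$ be an $\alpha$-sparse system over $\Fb$ with $\alpha\le1/2$, and let $W$ be a subspace of codimension $w$.
\begin{enumerate}
\item[(i)] The variety of all $Q\in Y$ with $\rank Q|_W\le i$ has dimension at most $\alpha(w+i)$.
\item[(ii)] The set of zeros of $Y$ in $W$ has codimension at least $r-\alpha w$ in $W$.
\end{enumerate}
\end{lemma}
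\begin{proof}
For (i), it is enough to consider the locally closed set on which the rank equals $i$. Let $Q$ be a point of this set and let $U$ be the radical of $Q|_W$. In a basis of $W$ ending with a basis of $U$, the matrix of $B_Q|_W$ consists of an invertible $i\times i$ block and zeros. The minors of order $i+1$ that border this block vanish on our set. Up to a nonzero factor, their differentials at $Q$ send $Q'$ to the entries of $B_{Q'}|_U$. Hence the tangent space at $Q$ lies in $Y(U)$, whose dimension is at most $\alpha(w+i)$.

For (ii), let $\F_q$ range over the finite fields over which $Y$ and $W$ are defined. By (i), the inner distribution over $\F_q$ satisfies $a_i(W)=O(q^{\alpha(w+i)})$ as $q\to\infty$. Hence $E_W(1/2)=O(q^{\alpha w})$, and Lemma~\ref{lem:count} gives
\[
N(W)=O(q^{\dim W-r+\alpha w}).
\]
By the Lang--Weil estimate~\cite{LanWei1954}, a variety of dimension $d$ has at least $(1+o(1))q^d$ points over those $\F_q$ over which its components are defined. This proves (ii).
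\end{proof}

\subsection{A nonvanishing theorem}

We now combine Lemma~\ref{lem:dimensions} with Theorem~\ref{thm:local}. In the language of~\cite{Fed1983}, the next result is an $F$-purity statement.

\begin{theorem}
\label{thm:nonvanishing}
Let $Q_1,\dots,Q_r$ be a basis of a $\frac14$-sparse system over $\Fb$. Then
\[
(Q_1\cdots Q_r)^{p-1}\notin(x_1^p,\dots,x_n^p).
\]
\end{theorem}

The passage from individual forms to the whole system is provided by a variant of Hochster's canonical element argument~\cite{Hoc1983}. We write $P=\Fb[\zeta_1,\dots,\zeta_r]$ and $\m=(\zeta_1,\dots,\zeta_r)$, and refer to~\cite[Section~3.5]{BruHer1998} for local cohomology.

\begin{lemma}
\label{lem:canonical}
Let $\phi:G\to F$ be a map of bounded chain complexes of finitely generated free $P$-modules that is nonzero on $H_0$. Suppose that $H_0(G)$ is supported at the origin and that the support of $H_j(G)$ has dimension at most $j$ for each $j\ge1$. Then $\phi_r\ne0$.
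\end{lemma}
\begin{proof}
Let $\check C$ be the \v Cech complex on $\zeta_1,\dots,\zeta_r$ that computes local cohomology, and let $\check C\to P$ be the projection onto its initial term. Let $U$ be the complement of the origin in affine $r$-space. There is an exact sequence
\[
H_0(G\otimes\check C)\to H_0(G)\to\mathbb H^0(U,G).
\]
The hypercohomology group on the right has a finite filtration whose factors are subquotients of the groups $H^j(U,H_j(G))$ with $j\ge0$. For $j=0$, this group is zero because $H_0(G)$ vanishes on $U$. For $j\ge1$, it is isomorphic to $H^{j+1}_\m(H_j(G))$. This is zero by Grothendieck's theorem that local cohomology vanishes above the dimension. Hence $H_0(G\otimes\check C)\to H_0(G)$ is surjective. By naturality, $\phi$ induces a nonzero map $H_0(G\otimes\check C)\to H_0(F\otimes\check C)$.

The only nonzero cohomology module of $\check C$ is $E=H^r_\m(P)$. Since $G$ and $F$ are bounded and free, the last map is identified with the map $H_r(G\otimes E)\to H_r(F\otimes E)$ induced by $\phi_r$. Therefore $\phi_r\ne0$.
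\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonvanishing}]
Let $C^j$ be the part of $C$ of weight $pj$. Regarding the $\zeta_\ell$ in~\eqref{eqn:D} as indeterminates, we obtain a cochain complex with terms $C^j\otimes P$. Let $G$ be its dual over $P$, so that $G_j=\Hom(C^j,P)$.

Let $t$, $\zeta$, $Q$, $i$, and $g$ be as in Theorem~\ref{thm:local}. Lemma~\ref{lem:dimensions}(ii) gives $r-g\le i/4$. Hence $(C,D_\zeta)$ is exact in all weights less than
\[
\tfrac12(p-1)\,i-\tfrac14(p-2)\,i=pi/4.
\]
So the fibre of $G$ at $\zeta$ is exact in degree $j$ whenever $i>4j$. By Nakayama's lemma, $H_j(G)$ then vanishes at $\zeta$. Thus, for $j\ge0$, the support of $H_j(G)$ lies in the image under $t\mapsto(t_1^p,\dots,t_r^p)$ of the variety of forms of rank at most $4j$. This image is the origin for $j=0$, and it has dimension at most $j$ by Lemma~\ref{lem:dimensions}(i).

Now consider the complex $\Lambda(f_1,\dots,f_r)\otimes P$ whose differential is multiplication by $\sum\zeta_\ell f_\ell$. Its dual $F$ satisfies $H_0(F)=P/\m$. Since $\partial z_\ell=0$, the algebra homomorphism given by $f_\ell\mapsto z_\ell$ is a map of complexes. Let $\phi:G\to F$ be its dual.

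Let $\epsilon\in G_0$ be the functional that extracts the coefficient of $1$. It is a cycle, because the image of $D_\zeta$ lies in the ideal generated by $x_1,\dots,x_n$. Since $\phi(\epsilon)=1$, the map $\phi$ is nonzero on $H_0$. Lemma~\ref{lem:canonical} shows that $\phi_r\ne0$, which means that
\[
z_1\cdots z_r=(Q_1\cdots Q_r)^{p-1}e_1\cdots e_r
\]
is nonzero in $C$.
\end{proof}

\section{Nonsingular zeros}
\label{sec:zeros}

In this section we remove the logarithm from the hypothesis of Corollary~\ref{cor:log}, at the price of obtaining only one zero.

\begin{theorem}
\label{thm:zero}
Every $\frac18$-sparse system over $\F_p$ has a nonsingular zero.
\end{theorem}

To detect nonsingularity we pass to the equations of the tangent bundle, as is done with jet schemes in~\cite{Mus2001}. Given a sparse system $Y$ over $\F_p$, let $T$ be the system on $\overline V\oplus\overline V$ consisting of the forms
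\[
(x,y)\mapsto Q(x)+B_{Q'}(x,y)\quad\text{with $Q,Q'\in\overline Y$}.
\]
Since $Y(V)=0$, the pair $(Q,Q')$ is determined by this form. Hence $T$ has dimension $2r$.

\begin{lemma}
\label{lem:tangent}
If $Y$ is $\alpha$-sparse, then $T$ is $2\alpha$-sparse.
\end{lemma}
\begin{proof}
The maps $(x,y)\mapsto(x,\lambda x+\mu y)$ with $\mu\ne0$ form a connected solvable group. This group preserves $T$, since $B_{Q'}(x,x)=2Q'(x)$. Fix $w$ and $k$. The subspaces $W$ of codimension $w$ with $\dim T(W)\ge k$ form a projective variety on which the group acts. If this variety is nonempty, then it contains a fixed point $W$, by Borel's fixed point theorem~\cite[Theorem~10.4]{Bor1991}.

Invariance under the maps with $\lambda=0$ gives $W=W_1\oplus W_2$, and invariance under the remaining maps gives $W_1\subseteq W_2$. The form defined by $(Q,Q')$ lies in $T(W)$ precisely when $Q\in\overline Y(W_1)$ and $Q'\in\overline Y(W_1,W_2)$. Proposition~\ref{pro:descent} now gives $k\le2\alpha w$.
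\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Let $Q_1,\dots,Q_r$ be a basis of the system and write $B_\ell=B_{Q_\ell}$. By Lemma~\ref{lem:tangent} and Theorem~\ref{thm:nonvanishing}, the polynomial
\[
\prod_{\ell=1}^rQ_\ell(x)^{p-1}B_\ell(x,y)^{p-1}
\]
contains a monomial $x^\mu y^\nu$ in which all exponents are less than $p$. Let $c(x)\in\F_p[x]$ be the coefficient of $y^\nu$ in $\prod_\ell B_\ell(x,y)^{p-1}$. It is homogeneous, and so $x^\mu$ is a monomial of maximal degree in
\[
f(x)=c(x)\prod_{\ell=1}^r\big(1-Q_\ell(x)^{p-1}\big).
\]
Replacing $x_k^p$ by $x_k$ lowers the degree of a term. Hence $x^\mu$ survives the reduction of $f$ modulo the polynomials $x_k^p-x_k$, and there is $v\in\F_p^n$ with $f(v)\ne0$. Then $v$ is a zero of the system and $c(v)\ne0$.

Suppose that the linear forms $B_1(v,y),\dots,B_r(v,y)$ are dependent. Then $\prod_\ell B_\ell(v,y)^{p-1}$ is homogeneous of degree $r(p-1)$ in at most $r-1$ linear forms. It therefore lies in $(y_1^p,\dots,y_n^p)$, which contradicts $c(v)\ne0$. So $v$ is nonsingular.
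\end{proof}

\section{Applications to $p$-adic forms}
\label{sec:padic}

We can now establish the bound~\eqref{eqn:main}.

\begin{theorem}
\label{thm:main}
Let $K$ be a finite extension of $\Q_p$. Then any $r$ quadratic forms in $n$ variables over $K$ have a nontrivial common zero, provided that $n\ge16r$ if $p$ is odd and $n\ge18r$ if $p=2$.
\end{theorem}

We need the following version of the minimisation argument. The usual proofs rely on an invariant of the system~\cite{Sch1980},~\cite{Hea2010}. We use a minimal counterexample instead.

\begin{lemma}
\label{lem:minimisation}
Let $\theta$ be a positive integer and suppose that $r$ is the least positive integer with $\beta(r,\Q_p)\ge2\theta r$. Then there is a system $Y$ of dimension $r$ over $\F_p$ that has no nonsingular zero and has the following property. If a $k$-dimensional subspace of $Y$ vanishes on a subspace of codimension $w$, then $w\ge\theta k$.
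\end{lemma}
\begin{proof}
Put $n=2\theta r$ and choose forms $Q_1,\dots,Q_r$ on $\Q_p^n$ without a nontrivial common zero. Write $Q_t=\sum t_\ell Q_\ell$ for $t\in\Q_p^r$. A \emph{model} is a pair of lattices $L\subset\Q_p^n$ and $M\subset\Q_p^r$ such that $Q_t(x)\in\Z_p$ for all $x\in L$ and $t\in M$. Models exist by scaling. To each model we attach the integer
\[
\Delta=\log_p\operatorname{vol}(L)+\theta\log_p\operatorname{vol}(M),
\]
where $\Z_p^n$ and $\Z_p^r$ have volume $1$.

We first show that $\Delta$ is bounded above. Suppose not. For each positive integer $h$, take a model with $\Delta>\theta rh$. There are bases $(v_i)$ of $\Z_p^n$ and $(\tau_j)$ of $\Z_p^r$ and integers $a_i$ and $b_j$ such that $(p^{a_i}v_i)$ is a basis of $L$ and $(p^{-b_j}\tau_j)$ is a basis of $M$. For real $s$, put
\[
I_s=\{i:a_i\le s\}\quad\text{and}\quad J_s=\{j:b_j>2s+h\}.
\]
The function $2\theta\abs{J_s}-(n-\abs{I_s})$ of $s$ has compact support, and its integral is
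\[
\theta\sum_j(b_j-h)-\sum_ia_i=\Delta-\theta rh>0.
\]
So we can choose $s$ with $2\theta\abs{J_s}>n-\abs{I_s}$. If $x$ is a $\Z_p$-combination of the $v_i$ with $i\in I_s$, then $p^{\lfloor s\rfloor}x\in L$. Hence $Q_{\tau_j}(x)\in p^h\Z_p$ for all $j\in J_s$.

Let $h\to\infty$ along a subsequence on which the two index sets are constant and the two bases converge. In the limit we obtain $k\ge1$ independent vectors $\tau_j$ such that the forms $Q_{\tau_j}$ vanish on a subspace $W$ with $\dim W>2\theta(r-k)$. Extend these vectors to a basis of $\Q_p^r$. The remaining $r-k$ forms have a nontrivial common zero in $W$, by the minimality of $r$ if $k<r$ and trivially if $k=r$. This is a contradiction.

Now take a model with maximal $\Delta$. Each element of $M/pM$ defines a quadratic form on $L/pL$. Suppose that a $k$-dimensional subspace of $M/pM$ vanishes on a subspace of $L/pL$ of codimension $w$. Let $M_0$ and $L_0$ be the preimages of these subspaces. Then $(L_0,p^{-1}M_0)$ is a model with value $\Delta-w+\theta k$, and so $w\ge\theta k$. The case $w=0$ shows that the forms on $L/pL$ constitute a system $Y$ of dimension $r$. By Hensel's lemma, a nonsingular zero of $Y$ would lift to a nontrivial common zero of $Q_1,\dots,Q_r$.
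\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $[K:\Q_p]=d$, then $r$ forms in $n$ variables over $K$ amount to $dr$ forms in $dn$ variables over $\Q_p$. So we may assume that $K=\Q_p$. Put $\theta=8$ for odd $p$ and $\theta=9$ for $p=2$. Suppose that the theorem is false and let $Y$ be the system given by Lemma~\ref{lem:minimisation}.

Let $W$ have codimension $w$ and put $k=\dim Y(W)$. For odd $p$, the forms in $Y(W)$ vanish on $W$, and so $w\ge8k$. For $p=2$, they are linear functions on $W$ and hence vanish on a subspace of codimension at most $w+k$. Then $w+k\ge9k$, and again $w\ge8k$. Thus $Y$ is $\frac18$-sparse and has no nonsingular zero, contrary to Theorem~\ref{thm:zero}.
\end{proof}

The same proof with Corollary~\ref{cor:log} in place of Theorem~\ref{thm:zero} gives the weaker bound $\beta(r,K)=O(r\log r)$ for fixed $K$ from inner distributions alone.

Rydin Myerson~\cite{Ryd2018} proved that the Hasse principle holds for every smooth complete intersection of $r$ quadrics in $\mathbb P^{n-1}_\Q$ with $n\ge9r$. Theorem~\ref{thm:main} supplies points over all the fields $\Q_p$ in a range of the same order, and so we obtain the following.

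\begin{corollary}
Let $X\subset\mathbb P^{n-1}_\Q$ be a smooth complete intersection of $r$ quadrics with $n\ge18r$. Then $X$ has a rational point if and only if it has a real point.
\end{corollary}

For odd $p$, our bound exceeds the conjectured value by two factors of $2$. One arises in Proposition~\ref{pro:descent}, and the other from the constant $\frac14$ in Theorem~\ref{thm:nonvanishing}. We do not know whether either of them can be avoided.

\appendix

\section{Computation of the cohomology}

Here we prove Theorem~\ref{thm:local}. We first treat a single form and then reduce the general case to a tensor product of two complexes.

Consider finite-dimensional graded modules over $\Fb[u]/(u^p)$, where $u$ has degree $2$ and acts on tensor products by $u\otimes1+1\otimes u$. Each such module is a direct sum of cyclic modules, which we call \emph{blocks}. A block of length $p$ is free. A block of length $\ell$ is \emph{centred} at $c$ if it occupies the degrees $c-\ell+1,c-\ell+3,\dots,c+\ell-1$.

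\begin{lemma}
\label{lem:blocks}
Let $Q$ be a nondegenerate quadratic form in $i$ variables over $\Fb$, and let $u$ act on $\Fb[x_1,\dots,x_i]/(x_1^p,\dots,x_i^p)$ as multiplication by $Q$. Then every block of length less than $p$ is centred at $(p-1)i/2$.
\end{lemma}
\begin{proof}
The form $Q$ is an orthogonal sum of forms $xy$ and, for odd $p$, possibly a form $z^2$. Our module is the tensor product of the corresponding modules. For $xy$, the blocks are generated by the monomials $x^a$ and $y^a$ and are centred at $p-1$. For $z^2$, they are generated by $1$ and $z$ and are centred at $(p-1)/2$.

Let $J_\ell$ be the block of length $\ell$ centred at $0$. Call a module \emph{balanced} if all its nonfree blocks are centred at $0$. After shifting degrees, it is enough to show that tensor products of balanced modules are balanced. The tensor product of a free module with any module is free, since $\Fb[u]/(u^p)$ is a Hopf algebra. Moreover, we have the well known decomposition
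\begin{equation}
J_2\otimes J_\ell\cong J_{\ell+1}\oplus J_{\ell-1}\quad\text{for $1\le\ell<p$}.   \label{eqn:CG}
\end{equation}
Indeed, in $\Fb[a,b]/(a^2,b^\ell)$ the element $u=a+b$ satisfies $u^\ell=\ell ab^{\ell-1}\ne0$ and $u^{\ell+1}=0$. So $1$ generates a direct summand of length $\ell+1$, and the quotient by it is generated by $a$ and has length $\ell-1$.

By~\eqref{eqn:CG}, all tensor powers of $J_2$ are balanced, and each $J_\ell$ is a direct summand of one of them. Hence $J_\ell\otimes J_m$ is a direct summand of a balanced module, and so is balanced by the Krull--Schmidt theorem.
\end{proof}

Next we simplify the differential. With the notation of Theorem~\ref{thm:local}, put $e=\sum t_\ell e_\ell$, so that $\partial e=Q$.

\begin{lemma}
\label{lem:conjugate}
The complex $(C,D_\zeta)$ is isomorphic to $(C,\partial+Q^{p-1}e)$ by a map that preserves weights.
\end{lemma}
\begin{proof}
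In the Koszul complex of the polynomial ring $\Fb[u_1,\dots,u_r]$ on its variables, the element
\[
\sum_\ell t_\ell^pu_\ell^{p-1}e_\ell-\Big(\sum_\ell t_\ell u_\ell\Big)^{p-1}e
\]
is a cycle. It is therefore the boundary of some $\sum_{k<\ell}b_{k\ell}\,e_ke_\ell$, where the $b_{k\ell}$ are homogeneous of degree $p-2$. Substitute $Q_\ell$ for $u_\ell$ and put
\[
b=\sum_{k<\ell}b_{k\ell}\,e_ke_\ell\quad\text{and}\quad\gamma=\prod_{k<\ell}(1+b_{k\ell}\,e_ke_\ell).
\]
Then $\sum\zeta_\ell z_\ell=Q^{p-1}e+\partial b$, and $\gamma$ is a central unit of weight $0$. Since $e_ke_\ell\,\partial(e_ke_\ell)=0$, we have $\partial\gamma=\gamma\,\partial b$. Hence $(\partial+Q^{p-1}e)(\gamma y)=\gamma D_\zeta y$ for all $y\in C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The second complex in Lemma~\ref{lem:conjugate} does not depend on the basis of $Y$. So we may assume that $Q=Q_1$ and that the differential is $D=\partial+Q_1^{p-1}e_1$.

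For odd $p$, we have $Q_1|_W=0$, and the restrictions of the forms in $Y$ generate an ideal of height $g$ in the coordinate ring $S$ of $W$. Since $\Fb$ is infinite, we may then choose the basis such that $Q_2|_W,\dots,Q_{g+1}|_W$ is a regular sequence in $S$.

Choose a complement of $W$ in $V$. Let $x'$ be coordinates on this complement and $x''$ coordinates on $W$, and write $A=A'\otimes A''$ accordingly. As an element of $A$, the form $Q_1$ is a nondegenerate form in the $i$ variables $x'$. (For $p=2$, the restriction $Q_1|_W$ is the square of a linear form and so is zero in $A$.) We have $C=C'\otimes C''$, where
\[
C'=A'\otimes\Lambda(e_1)\quad\text{and}\quad C''=A''\otimes\Lambda(e_2,\dots,e_r).
\]

Introduce an auxiliary grading in which $x'$ and $e_1$ have degree $0$, the variables $x''$ have degree $1$, and $e_2,\dots,e_r$ have degree $2$. The operator $D$ does not increase this degree. Its part that preserves the degree is the differential of the tensor product of two complexes. The first is $(C',D')$, where
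\[
D'a=Q_1^{p-1}ae_1\quad\text{and}\quad D'(ae_1)=Q_1a\quad\text{for $a\in A'$}.
\]
The second is the Koszul complex $C''$ of $Q_2|_W,\dots,Q_r|_W$ over $A''$. A finitely filtered complex is exact wherever its associated graded complex is exact. By the K\"unneth formula, it is therefore enough to bound from below the weights in which $C'$ and $C''$ have cohomology.

Decompose $A'$ into blocks for $Q_1$. Free blocks contribute nothing to the cohomology of $C'$. By Lemma~\ref{lem:blocks}, a block of length $\ell<p$ is centred at $c=(p-1)i/2$. It contributes its generator, of weight $c-\ell+1$, and its socle multiplied by $e_1$, of weight $c+\ell-1-(p-2)$. Hence all cohomology of $C'$ has weight at least
\begin{equation}
\tfrac12(p-1)\,i-(p-2).   \label{eqn:first}
\end{equation}

We claim that all cohomology of $C''$ has weight at least
\begin{equation}
-(p-2)(r-1-g).   \label{eqn:second}
\end{equation}
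For $p=2$, this is clear because all weights are nonnegative. So let $p$ be odd, and let $I$ be the ideal of $S$ generated by $Q_2|_W,\dots,Q_{g+1}|_W$. The $m$th Koszul homology of this regular sequence over $A''$ is $\Tor^S_m(S/I,A'')$, graded such that each $e_\ell$ has degree $2$. We can also compute this module from the Koszul resolution of $A''$ on the $p$th powers of the variables $x''$, whose $m$th term is generated in degree $pm$. So a nonzero homogeneous class with coefficients of degree $d$ satisfies $d+2m\ge pm$. Its weight $d-(p-2)m$ is therefore nonnegative.

Now adjoin the remaining $r-1-g$ generators $e_\ell$ one at a time. At each step, the new complex is an extension of the old one by a copy of it multiplied by $e_\ell$. Hence the least weight of the cohomology drops by at most $p-2$. This proves the claim, and adding~\eqref{eqn:first} and~\eqref{eqn:second} gives the bound in the theorem.
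\end{proof}

\end{document}
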